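\documentclass{amsart}

\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\divi}{div}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cZ}{{\mathcal Z}}

\begin{document}
\title{Beilinson's conjecture in top degree holds Zariski locally}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Beilinson \cite[\S 6]{beilinson} conjectured that the regulator from the
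motivic cohomology of a smooth complex variety $U$ to its absolute Hodge
cohomology has dense image. On the diagonal of the higher Chow groups, this
concerns the map
$$reg:CH^n(U,n)\otimes\Q\to H^n_{\cH}(U,\Q(n)),$$
whose target is an extension
$$0\to \frac{H^{n-1}(U,\C)}{H^{n-1}(U,\Q(n))}\to H^n_{\cH}(U,\Q(n))\to BH^n(U)\to 0$$
of the space $BH^n(U)=\Hom_{MHS}(\Q(-n),H^n(U,\Q))$. So the conjecture has two
halves. The discrete half asks for surjectivity onto $BH^n(U)$. This is the
Beilinson--Hodge conjecture studied by Asakura and Saito \cite{as}. Arapura and
Kumar \cite{ak} proved it for semiabelian varieties and products of curves, by
showing that products of units suffice. Chatzistamatiou \cite{chatz} proved it
for $n=2$ when a smooth compactification has $CH_0\otimes\Q=\Q$.

The continuous half asks that the cycles with trivial image in $BH^n(U)$ span
the real vector space $H^{n-1}(U,\C)/H^{n-1}(U,\R(n))$. This is a form of the
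Hodge-$\cD$ conjecture \cite{jannsenD}, and over number fields it belongs to
Beilinson's conjectures on $L$-values \cite{beilinsonL}. Over $\C$ it is false as
it stands. Collino \cite{collino} showed that it fails for $n=2$ on a very
general projective curve of genus at least two, and Kerr \cite{kerr} has similar
results for $n=\dim U+1$ on complete intersections. Lewis \cite{lewis} has
proposed enlarging the source of the regulator. For Hodge classes, de Jeu and
Lewis \cite{djl} propose instead that one be allowed to shrink $U$.

We prove that, with this last proviso, the conjecture holds for \emph{every}
variety in degree $n=\dim U+1$. This is the largest degree in which the target
is nonzero for affine $U$. More precisely, a smooth complex variety of dimension
$d$ has a basis of affine open sets $U$ on which the regulators of products of
$d+1$ units are dense in $H^{d+1}_\cD(U,\Z(d+1))$. A smooth variety over a number
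field has a basis of affine open sets on which they span real Deligne cohomology,
taken at all archimedean places together. As far as we know, no nontrivial case
of the conjecture with $n\ge2$ had been proved for all varieties, even locally.
As a consequence, we complete the theorem of \cite{ak}: for semiabelian varieties
and products of curves, both halves of the conjecture hold in all degrees after
shrinking.

There are two things that we do not prove. We obtain no new Hodge classes in the
image of the regulator for $2\le n\le d$, so the conjecture of \cite{djl} is not
settled here. And our cycles need not extend to a projective model, as Collino's
theorem shows.

The open sets are complements of many general hyperplane sections, and the method
is to show that each new hyperplane makes the cokernel of the regulator smaller.
For this we continue the regulator analytically around the locus where $d+1$
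boundary components acquire a common point. There it jumps by the class of a
vanishing simplex, of the kind studied by Pham \cite{pham}, and these classes span
the cohomology. The use of unipotent monodromy is in the spirit of \cite{andre}
and \cite{ak}. The idea of combining real analyticity of the regulator with
degeneration is due to Chen and Lewis \cite{cl}, who applied it to $K_1$ of K3
surfaces.

\section{Reduction lemma}

Fix a subfield $k\subseteq\C$, and let $K=\R$ or $\C$ be its closure. Varieties
are of pure dimension, but need not be geometrically connected. Their cohomology
is that of their complex points. A variety over a number field is regarded as a
variety over $k=\Q$, so that all of its archimedean places are counted. We often
use Artin's vanishing theorem: an affine variety of dimension $d$ has no
cohomology above degree $d$.

Let $U$ be smooth and affine of dimension $d$ over $K$. Then
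$$H^{d+1}_\cD(U_\C,\Z(d+1))=H^d(U,\C)/H^d(U,\Z(d+1)).$$
A unit has a class in $H^1_\cD(U_\C,\Z(1))$. Taking cup products \cite{ev} and
dividing by $(2\pi i)^{d+1}$ gives a homomorphism
$$\rho:(\OO(U)^*)^{\otimes (d+1)}\to H^d(U,\C)/H^d(U,\Z).$$
This is the regulator of the product of the units in $CH^{d+1}(U,d+1)$. The real
regulator is $r=\im\rho\in H^d(U,\R)$.

If $K=\C$, let $\Pi$ be the identity of $H^d(U,\C)$. If $K=\R$, let
$\Pi=\frac12(1+(-1)^dF_\infty)$, where $F_\infty$ is induced by conjugation on
$U(\C)$. In either case
$$T(U)=\Pi H^d(U,\R)$$
is the real Deligne cohomology group $H^{d+1}_\cD(U_{/K},\R(d+1))$. When $K=\R$ we
have $F_\infty\bar\rho=(-1)^{d+1}\rho$. Therefore $r$ takes values in $T(U)$, and
any lift $\tilde\rho\in H^d(U,\C)$ of a value of $\rho$ satisfies
\begin{equation}\label{eq:real}
 \Pi\tilde\rho-ir\in \tfrac12H^d(U,\Z).
\end{equation}

Suppose that $U=U'-Y$, where $U'$ is smooth and affine and $Y$ is the zero scheme
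of a function $f$, assumed to be a smooth divisor. The Gysin sequence gives an
exact sequence
\begin{equation}\label{eq:gysin}
 T(U')\to T(U)\xrightarrow{\ \Res\ }T(Y)\to0 .
\end{equation}
Since the Gysin sequence in Deligne cohomology respects products with classes
from $U'$ \cite{jannsenD}, we have
\begin{equation}\label{eq:res}
 \Res r(f\otimes\sigma)=\pm r(\sigma|_Y)\qquad
 \text{for }\sigma\in(\OO(U')^*)^{\otimes d}.
\end{equation}

We need compactifications carrying enough units. A \emph{frame} of dimension $d$
consists of a smooth projective variety $X\subseteq\PP^m$ of dimension $d$, a
simple normal crossing divisor $D=\sum D_j$, and a lattice $G_0$ with a
homomorphism to $\OO(X-D)^*$. The $D_j$ are smooth, but may be disconnected or
empty. We write $D_J=\bigcap_{j\in J}D_j$, with $D_\emptyset=X$. We require the
following.
\begin{enumerate}
\item[(a)] At least $d+1$ of the $D_j$ are hyperplane sections. One of these,
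$D_\infty$, is cut out by the hyperplane at infinity.
\item[(b)] There are linear forms $v_j:G_0\to\Z$ with $\divi h=\sum v_j(h)D_j$,
and the map $(v_j)_{j\in J}:G_0\to\Z^J$ is onto whenever $D_J\ne\emptyset$.
\end{enumerate}
A hyperplane section of a frame which is transverse to all the $D_J$ is again a
frame.

\begin{lemma}\label{lemma:frame}
Let $x$ be a closed point of a smooth quasiprojective variety $U_0$ over $k$.
There is a frame over $k$ with $x\in X-D\subseteq U_0$.
\end{lemma}

\begin{proof}
Choose a smooth projective compactification $X$ whose boundary is a simple normal
crossing divisor $\sum E_a$. Choose $L$ so that $L$ and all the $L(-E_a)$ are very
ample, and embed $X$ by $L$. Let $D$ consist of the $E_a$ together with $d+1$
general members of each of these linear systems. By Bertini's theorem, $D$ has
simple normal crossings and misses $x$.

If $D_J\neq\emptyset$ then $|J|\le d$, so each of the linear systems contributes a
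component whose index is not in $J$. For $j\in J$ we can therefore find a rational
function $h$ whose divisor is $D_j$ plus a combination of components outside $J$.
Indeed, if $D_j$ is one of the added divisors, we subtract another member of its
linear system. If $D_j=E_a$, we add a member of $|L(-E_a)|$ and subtract a member
of $|L|$. Let $G_0$ be the free abelian group on these functions.
\end{proof}

Fix a frame over $K$. Let $V$ be the space of complex linear forms on $\PP^m$. We
also regard them as polynomials of degree at most one on $\A^m$. For
$b=(f_1,\ldots,f_N)\in V^N$, let $Z_i\subset X$ be the hyperplane section defined by
$f_i$. Let $B_N\subset V^N$ be the Zariski open set where $D+\sum Z_i$ is a simple
normal crossing divisor. The smooth affine varieties
$$U_b=X-D-Z_1-\cdots-Z_N$$
form a topologically locally trivial family $\pi:\cU\to B_N$. We write $b^i$ for $b$
with $f_i$ omitted. It defines a point of $B_{N-1}$ both for the frame $X$ and for
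the frame $Z_i$.

Let $G_N$ be the direct sum of $G_0$ and the free abelian group on
$f_1,\ldots,f_N$. It maps to $\OO(\cU)^*$. Extend the $v_j$ to $G_N$ by setting
$v_\infty(f_i)=-1$ and $v_j(f_i)=0$ otherwise. Let $w_i:G_N\to \Z$ be the exponent
of $f_i$. Thus $v_j$ and $w_i$ are the orders of vanishing along $D_j$ and $Z_i$.
The ratios $f_i/f_a$ generate a subgroup $G_N^1$ on which all the $v_j$ vanish. We
will only use the symbols in
$$S_N=G_N^{\otimes d}\otimes G_N^1 .$$
For $\tau\in G_N^{\otimes(d+1)}$, we write $\rho_\tau(b)$ and $r_\tau(b)$ for its
regulators on $U_b$.

A \emph{corner type} is a pair $(J,I)$, with $I\subseteq\{1,\ldots,N\}$, such that
$$|J|+|I|=d+1,\qquad I\ne\emptyset,\qquad D_J\neq\emptyset .$$
It determines, up to sign, a linear form $\ell=\ell_{J,I}$ on $G_N^{\otimes(d+1)}$.
Its value on $g_0\otimes\cdots\otimes g_d$ is the determinant of the matrix obtained
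by applying the $v_j$ with $j\in J$ and the $w_i$ with $i\in I$ to $g_0,\ldots,g_d$.
If $N\ge d+2$, then $\ell$ takes the value $1$ on $S_N$. To see this, use the
elements of $G_0$ given by (b), together with the ratios $f_i/f_a$ for $i\in I$ and
some fixed $a\notin I$.

For $b\in B_N(K)$, let $\Lambda_b\subseteq T(U_b)$ be the real span of the
$r_\tau(b)$ with $\tau\in S_N$, and put
$$Q_b=T(U_b)/\Lambda_b .$$
Let $\Lambda_b^\ell$ be the span of those $r_\tau(b)$ with $\tau\in S_N$ and
$\ell(\tau)=0$. Call $b$ \emph{good} if $Q_b=0$ and $\Lambda^\ell_b=\Lambda_b$ for
every corner type.

\begin{lemma}\label{lemma:key}
Let $b\in B_N(K)$. Suppose that $d=0$, or that $b^i$ is good for the frame $Z_i$.
Then restriction $Q_{b^i}\to Q_b$ is surjective. If it is bijective, then
$\Lambda_b^\ell=\Lambda_b$ for every corner type $(J,I)$ with $i\in I$.
\end{lemma}

\begin{proof}
We apply \eqref{eq:gysin} to $U'=U_{b^i}$ and $Y=Z_i\cap U'$. If $d=0$, then $Y$ is
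empty. Otherwise, let $\sigma$ run over the group $S_{N-1}$ of the frame $Z_i$. The
symbols $f_i\otimes\sigma$ lie in $S_N$, and by \eqref{eq:res} the residues of their
regulators span $T(Y)$. This proves the first statement.

Now suppose that $i\in I$. Expanding the determinant along the row $w_i$ gives
$$\ell_{J,I}(f_i\otimes\sigma)=\pm\ell_{J,I-\{i\}}(\sigma).$$
If $I=\{i\}$, the right side is zero, because the last entry of $\sigma$ is killed
by all the $v_j$. If $|I|>1$, then $D_J$ has positive dimension and so meets $Z_i$.
Hence $(J,I-\{i\})$ is a corner type of $Z_i$, and we can use the fact that $b^i$ is
good. In both cases $\Res\Lambda^\ell_b=T(Y)$.

Any element of $\Lambda_b$ is therefore congruent modulo $\Lambda_b^\ell$ to an
element $\xi\in\Lambda_b$ coming from $T(U')$. If $Q_{b^i}\to Q_b$ is injective, then
$\xi$ comes from $\Lambda_{b^i}$. But $\ell$ kills every symbol which does not involve
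$f_i$, so $\xi\in\Lambda^\ell_b$.
\end{proof}

\section{Monodromy}

In this section we work over $\C$, and cohomology has rational coefficients unless
otherwise indicated. Let $\cH=R^d\pi_*\Q$. The fibres of $\pi$ have no cohomology
above degree $d$. So for any space $B'$ mapping to $B_N$, the Leray spectral
sequence gives a natural map
\begin{equation}\label{eq:leray}
 H^{d+1}(\cU\times_{B_N}B')\to H^1(B',\cH).
\end{equation}

We first move one hyperplane at a time. Fix $i$ and $b^i\in B_{N-1}$, and put
$$D'=D+\sum_{a\ne i}Z_a,\qquad U'=X-D'.$$
We rename the $D_j$ and these $Z_a$ as $D'_j$. A \emph{stratum} is a connected
component of some $D'_J$, including $D'_\emptyset=X$. The forms $f_i$ for which
$b\notin B_N$ make up a closed set $\Sigma\subset V$, namely the union of the cones
over the dual varieties of the strata. By the biduality theorem
\cite[chap.~1]{gkz}, distinct strata have distinct duals. Moreover, if the dual of a
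stratum is a hypersurface, then its general point is tangent to the stratum at just
one point. Thus a general point $g$ of a codimension one component of $\Sigma$ is of
one of two kinds.
\begin{enumerate}
\item[(T)] The hyperplane $g=0$ is tangent to one stratum of positive dimension, at a
single point $p$, and it is transverse to all other strata.
\item[(C)] The hyperplane $g=0$ contains one zero dimensional stratum $p$, and it is
transverse to all other strata.
\end{enumerate}
Here a hyperplane is transverse to a point if it misses it. Choose a linear form $u$
which does not vanish at $p$, and let $f_i=g+tu$, with $t$ in a small disc $\DD$. For
general $u$, the boundary of $\DD$ is a meridian of $\Sigma$. Let
$\cZ\subset X\times\DD$ be the divisor $g+tu=0$, and put
$$\cU_\DD=(U'\times\DD)-\cZ .$$
We write $Z_t$ and $U_t$ for the fibres of $\cZ$ and $\cU_\DD$. Since $u(p)\neq0$, the
divisor $\cZ+D'\times\DD$ has normal crossings. In case (C), exactly $d+1$ of its
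branches pass through $(p,0)$. They determine a corner type, and a small torus
$(S^1)^{d+1}\subset\cU_\DD$.

\begin{lemma}\label{lemma:local}
In case \textup{(T)}, $H^{d+1}(\cU_\DD)=0$. In case \textup{(C)}, evaluation on the
small torus gives an isomorphism $H^{d+1}(\cU_\DD)\cong\Q$, and the monodromy around
$t=0$ acts trivially on $H^d(U_t)$.
\end{lemma}

\begin{proof}
Let $\cZ^\circ=\cZ\cap(U'\times\DD)$. As $U'$ is affine, the residue is an isomorphism
$H^{d+1}(\cU_\DD)\cong H^d(\cZ^\circ)$. Let $P$ be the derived direct image of $\Q$ under
$U'\subset X$, and use the same letter for its pullbacks. Its cohomology sheaves are
$$\cH^q(P)=\bigoplus_{|J|=q}\Q_{D'_J}.$$
By transversality, and then by proper base change on the small disc,
$$H^*(\cZ^\circ)=H^*(\cZ,P)=H^*(Z_0,P).$$

The point $p$ lies on at most $d$ of the $D'_j$. So by (a), one of the hyperplane
sections $E$ in $D$ misses $p$. Near $E$, the divisor $Z_0+D'$ has normal crossings.
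Hence $P|_{Z_0}$ is the derived direct image of its restriction to $Z_0-E$. We get a
spectral sequence
$$E_2^{a,q}=\bigoplus_{|J|=q}H^a\big((Z_0\cap D'_J)-E\big)\ \Longrightarrow\
 H^{a+q}(\cZ^\circ).$$
For $q<d$, the varieties that occur are affine of dimension at most $d-q-1$, so
$E_2^{a,q}=0$ when $a+q\ge d$. For $q=d$, they are all empty in case (T). In case (C),
their union is the single point $p$, and $H^d(\cZ^\circ)$ maps isomorphically onto the
stalk of $\cH^d(P)$ at $p$. This proves the statements about $H^{d+1}(\cU_\DD)$.

In case (C), the maps $\cZ\cap(D'_J\times\DD)\to\DD$ are smooth and proper for $|J|<d$.
For $t\ne0$, the fibre $Z_t$ misses the zero dimensional strata. Therefore the
composite
$$H^{d-1}(\cZ,\tau_{\le d-1}P)\to H^{d-1}(\cZ^\circ)\to H^{d-1}(Z_t,P)=H^{d-1}(Z_t\cap U')$$
is an isomorphism, and the second arrow is onto. Comparing the Gysin sequences
$$
\begin{array}{ccccccc}
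H^d(U'\times\DD)&\to& H^d(\cU_\DD)&\to& H^{d-1}(\cZ^\circ)&\to&0\\
\downarrow{\scriptstyle\cong}&&\downarrow&&\downarrow&&\\
H^d(U')&\to& H^d(U_t)&\to& H^{d-1}(Z_t\cap U')&\to&0
\end{array}
$$
shows that $H^d(\cU_\DD)\to H^d(U_t)$ is onto. So the monodromy is trivial.
\end{proof}

Fix $b\in B_N$. A \emph{corner loop} at $b$ follows a path in $B_N$ to the boundary of
a disc of kind (C), for any index $i$ and any values of the other forms. It then goes
once around the boundary and returns along the path. A corner loop $\lambda$ has a
corner type, and it acts trivially on $H^d(U_b)$. Apply \eqref{eq:leray} on the
boundary circle to the generator of $H^{d+1}(\cU_\DD)$, and transport the result back
along the path. We obtain a class
$$\Delta_\lambda\in H^d(U_b),$$
well defined up to sign.

\begin{lemma}\label{lemma:jump}
Let $\tau\in G_N^{\otimes(d+1)}$. Then $\rho_\tau$ lifts to a holomorphic map
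$\tilde\rho_\tau$ from the universal cover of $B_N$ to $H^d(U_b,\C)$. Analytic
continuation along a corner loop $\lambda$ of type $\ell$ changes it into
$$\tilde\rho_\tau+\ell(\tau)\Delta_\lambda ,$$
for a choice of the sign of $\Delta_\lambda$ which does not depend on $\tau$.
\end{lemma}

\begin{proof}
The cup product of the units on $\cU$ lies in the hypercohomology of the analytic
Deligne complex $\Z(d+1)\to\OO\to\cdots\to\Omega^d$. Map this to the same complex made
of relative forms. By the relative Poincar\'e lemma, the latter is quasi-isomorphic to
$(\pi^{-1}\OO_{B_N}/\Z(d+1))[-1]$. After dividing by $(2\pi i)^{d+1}$, we have a class in
$H^d(\cU,\pi^{-1}\OO_{B_N}/\Z)$ which restricts to $\rho_\tau$ on each fibre. Its image
in $H^{d+1}(\cU,\Z)$ under the connecting map is, up to sign, the cup product $[\tau]$ of
the classes $\frac1{2\pi i}d\log$ of the entries of $\tau$.

Since $\pi$ is topologically locally trivial and $R^{d+1}\pi_*\Z=0$, it follows that
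$\rho_\tau$ is a section of $(\cH\otimes\OO_{B_N})/\cH_\Z$. The monodromy cocycle of a
local lift represents the image of $\pm[\tau]$ under \eqref{eq:leray}. The class $[\tau]$
extends to $\cU_\DD$, and its value on the small torus is the determinant of the orders
of vanishing of the entries of $\tau$. This is $\ell(\tau)$, so the formula follows from
lemma~\ref{lemma:local}.
\end{proof}

\begin{thm}\label{thm:span}
If $N\ge d+1$, then the classes $\Delta_\lambda$ of the corner loops at $b$ span
$H^d(U_b,\Q)$.
\end{thm}

\begin{proof}
Conjugates of corner loops are corner loops. So the spans in question form a local
subsystem $\cV\subseteq\cH$. Let $U'=U_{b^N}$ and $Y=Z_N\cap U'$.

We claim that the residue maps $\cV_b$ onto $H^{d-1}(Y)$. There is nothing to prove if
$d=0$. Otherwise, by induction on $d$, the space $H^{d-1}(Y)$ is spanned by the classes
of the corner loops of the frame $Z_N$. Such a loop is given by an index $i<N$, forms
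$f_a$ for $a\ne i,N$, a point $p\in Z_N$, a form $g$ vanishing at $p$, and a path. We can
perturb these data without changing the homotopy class of the loop. By Bertini's
theorem we may thus assume, first, that the $f_a$ together with $f_N$ define a point of
$B_{N-1}$ for $X$, and then that $g$ is of kind (C) for $X$. We may also move the path off
any proper subvariety. With $f_N$ held fixed, we now have a corner loop $\lambda$ for $X$.
The residue along $Z_N$ takes the generator of $H^{d+1}(\cU_\DD)$ to the corresponding
generator for $Z_N$, since both are normalized by their values on the small tori. So
$\Res\Delta_\lambda$ is the class of the given loop, up to sign. This proves the claim.

Now fix $b^N$, and let $f_N$ vary in $V-\Sigma$. By the claim and the Gysin sequence,
$H^d(U')\to\cH/\cV$ is surjective. Hence $\cH/\cV$ is a constant local system on
$V-\Sigma$, say with fibre $M$. Given $\alpha\in H^d(U')$, consider the class
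$$\kappa=\big[\tfrac1{2\pi i}d\log f_N\big]\cup\alpha$$
on the total space over $V-\Sigma$. By \eqref{eq:leray} it defines a homomorphism
$$\bar\kappa:H_1(V-\Sigma,\Z)\to M .$$
The source is generated by meridians, and $\kappa$ extends to each $\cU_\DD$. By
lemma~\ref{lemma:local}, its value on a meridian is zero in case (T), and is a multiple of
some $\Delta_\lambda\in\cV$ in case (C). So $\bar\kappa=0$.

On the other hand, consider the loop $e^{2\pi i\theta}f_N$, for $0\le\theta\le1$. The total
space over it is $S^1\times U_b$, and there $\kappa=[d\theta]\cup\alpha$ because
$H^{d+1}(U_b)=0$. The value of $\bar\kappa$ on this loop is therefore the image of
$\pm\alpha$. Thus the surjection $H^d(U')\to M$ is zero, and $M=0$.
\end{proof}

\section{Main theorem}

The topology used on $B_N(K)$ is the classical one. By lemma~\ref{lemma:jump}, the real
regulators $r_\tau(b)$ are real analytic in $b$. So being good is an open condition.
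Also $\dim Q_b$ is upper semicontinuous, and hence it is locally constant on a dense open
subset $B_N^\circ\subseteq B_N(K)$.

\begin{lemma}\label{lemma:rank}
Let $N\ge d+2$ and $b\in B_N^\circ$. If $\Lambda^\ell_b=\Lambda_b$ for every corner type,
then $Q_b=0$.
\end{lemma}

\begin{proof}
Let $\lambda$ be a corner loop at $b$, of type $\ell$. Choose
$\tau_1,\ldots,\tau_c\in S_N\cap\ker\ell$ whose real regulators form a basis of
$\Lambda_b$, and choose $\tau_0\in S_N$ with $\ell(\tau_0)=1$. Identify the cohomology of
nearby fibres with that of $U_b$. Since $b\in B_N^\circ$,
\begin{equation}\label{eq:wedge}
 r_{\tau_0}(s)\wedge\cdots\wedge r_{\tau_c}(s)=0
\end{equation}
for all $s\in B_N(K)$ near $b$.

Put $\epsilon=1/i$ if $K=\R$, and $\epsilon=1/(2i)$ if $K=\C$. For complex $s$ near $b$,
define the holomorphic functions
$$\Phi_\tau(s)=r_\tau(b)+\epsilon\,\Pi\big(\tilde\rho_\tau(s)-\tilde\rho_\tau(b)\big),$$
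where $\Pi$ is the fixed operator on $H^d(U_b,\C)$. We claim that
\begin{equation}\label{eq:hol}
 \Phi_{\tau_0}(s)\wedge\cdots\wedge\Phi_{\tau_c}(s)=0 .
\end{equation}
If $K=\R$, then $\Phi_\tau=r_\tau$ at real points by \eqref{eq:real}, and a holomorphic
function which vanishes at all real points near $b$ is zero. If $K=\C$, consider
$$\bigwedge_{a=0}^c\frac{\tilde\rho_{\tau_a}(s)-\overline{\tilde\rho_{\tau_a}(s')}}{2i}.$$
This is holomorphic in $s$ and antiholomorphic in $s'$. It vanishes for $s=s'$ by
\eqref{eq:wedge}, so it vanishes identically. Setting $s'=b$ gives \eqref{eq:hol}.

Continue \eqref{eq:hol} analytically along $\lambda$, and evaluate at $b$. By
lemma~\ref{lemma:jump} only the first factor changes, and we find that
$$\big(r_{\tau_0}(b)+\epsilon\,\Pi\Delta_\lambda\big)\wedge r_{\tau_1}(b)\wedge\cdots
 \wedge r_{\tau_c}(b)=0 .$$
So $\Pi\Delta_\lambda$ lies in $\Lambda_b\otimes\C$. Being real, it lies in $\Lambda_b$. By
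theorem~\ref{thm:span}, these classes span $T(U_b)$.
\end{proof}

\begin{thm}\label{thm:main}
Let $X$ be a frame of dimension $d$ over $K$. For all sufficiently large $N$, the
following hold.
\begin{enumerate}
\item For $b$ in a dense open subset of $B_N(K)$, the real regulators $r_\tau(b)$ with
$\tau\in S_N$ span $H^{d+1}_\cD(U_{b/K},\R(d+1))$.
\item If $K=\C$, then for $b$ outside a meagre subset of $B_N$, the regulators of the
elements of $S_N$ are dense in $H^{d+1}_\cD(U_b,\Z(d+1))$.
\end{enumerate}
\end{thm}

\begin{proof}
By a \emph{section} of dimension $e$, we mean a frame obtained from $X$ by $d-e$ successive
transverse hyperplane sections defined over $K$. Remove $D$ and $N$ further transverse
hyperplanes from such a section, and let $\beta(e,N)$ be the $e$th Betti number of what is
left. This depends only on $e$ and $N$, because these varieties form a locally trivial
family over the connected space $B_{d-e+N}$. Put
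$$N_{-1}=d+1,\qquad N_e=N_{e-1}+\beta(e,N_{e-1})+1 .$$
We prove the following by induction on $e\geq0$. \emph{For every section of dimension $e$
and every $N\ge N_e$, the good points are dense in $B_N(K)$.} The case $e=d$ gives (1).

Fix a section of dimension $e$, and let all notation refer to it. Let $q_N$ be the maximum
of $\dim Q_b$ on $B_N^\circ$. Suppose that $N>N_{e-1}$. Let $W$ be the set of
$b\in B_N^\circ$ such that, for every $i$, the point $b^i$ lies in $B^\circ_{N-1}$ and, if
$e>0$, is good for $Z_i$. The last condition is open in $b$ by \eqref{eq:res}. For each
fixed $f_i$ it is dense in the other variables, by induction. So $W$ is open and dense.

For $b\in W$, lemma~\ref{lemma:key} gives surjections $Q_{b^i}\to Q_b$. In particular
$\dim Q_b\le q_{N-1}$. If equality holds, then all of these surjections are bijective. Since
every corner type has $I\neq\emptyset$, the same lemma then shows that
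$\Lambda_b^\ell=\Lambda_b$ for all $\ell$. In that case $Q_b=0$ by lemma~\ref{lemma:rank}. We
conclude that
$$q_N\le\max(q_{N-1}-1,\,0).$$
Since $q_{N_{e-1}}\le\beta(e,N_{e-1})$, we have $q_N=0$ for $N\ge N_e-1$. For $N\ge N_e$ and
$b\in W$, the spaces $Q_{b^i}$ and $Q_b$ are thus all zero. So $b$ is good by
lemma~\ref{lemma:key}, and the induction is complete.

To prove (2), it is enough to work in a small ball $\Omega\subset B_N$ of good points,
centred at $b$. Write $H_\Z$ for $H^d(U_b,\Z)$ modulo torsion, and let $c$ be its rank. As
$S_N$ is free, we can choose the lifts $\tilde\rho_\tau$ on $\Omega$ to be additive in $\tau$.
Suppose that the $\rho_\tau(s)$ are not dense in $H_\C/H_\Z$. Then they are killed by a
nontrivial continuous character. So there are $\gamma\in\Hom(H_\Z,\Z)$ and
$\delta\in\Hom(H_\R,\R)$, not both zero, and $\nu\in\Hom(S_N,\Z)$, such that
$$\gamma(\re\tilde\rho_\tau(s))+\delta(r_\tau(s))=\nu(\tau)\qquad\text{for all }\tau\in S_N .$$
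Since the $r_\tau(s)$ span $H_\R$, we have $(\gamma,\nu)\neq(0,0)$. The equation says that the
vectors
$$x_\tau(s)=\big(r_\tau(s),\ \gamma(\re\tilde\rho_\tau(s))-\nu(\tau)\big)\in H_\R\oplus\R$$
lie in the graph of $-\delta$, so they span a space of dimension $c$. For fixed
$(\gamma,\nu)$, this rank condition defines a real analytic subset of $\Omega$. There are only
countably many pairs $(\gamma,\nu)$. It therefore suffices to show that the subset is proper
when $(\gamma,\nu)\ne(0,0)$.

Suppose that it is all of $\Omega$. The $x_\tau(b)$ then span the graph of $-\delta$ for some
$\delta\in\Hom(H_\R,\R)$. Given a corner loop $\lambda$, choose $\tau_0,\ldots,\tau_c$ as in
the proof of lemma~\ref{lemma:rank}, which is possible because $b$ is good. Then
$x_{\tau_0}(s)\wedge\cdots\wedge x_{\tau_c}(s)=0$ on $\Omega$. As in that proof, we may replace
$\overline{\tilde\rho_\tau(s)}$ by $\overline{\tilde\rho_\tau(b)}$ in this identity, and then
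continue it along $\lambda$. This shows that
$$\big(\Delta_\lambda/(2i),\ \gamma(\Delta_\lambda)/2\big)$$
lies in the complexified graph of $-\delta$. In other words,
$\gamma(\Delta_\lambda)=i\,\delta(\Delta_\lambda)$. The left side is real and the right side is
imaginary, so both vanish. By theorem~\ref{thm:span}, $\gamma=\delta=0$, and then $\nu=0$ as
well.
\end{proof}

\begin{cor}\label{cor:basis}
A smooth variety of dimension $d$ over $k\subseteq\C$ has a basis of affine open sets $U$ for
which
$$reg:(\OO(U)^*)^{\otimes(d+1)}\otimes\R\to H^{d+1}_\cD(U_{/K},\R(d+1))$$
is surjective. If $k=\C$, they can be chosen so that the image of $CH^{d+1}(U,d+1)$ is dense in
$H^{d+1}_\cD(U,\Z(d+1))$. In particular, Beilinson's conjecture holds for them in degree $d+1$.
\end{cor}

\begin{proof}
Given a closed point $x$ and an affine neighbourhood of it, choose a frame by
lemma~\ref{lemma:frame}. The condition $x\in U_b$ is Zariski open and dense in $b$, and
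$B_N(k)$ is dense in $B_N(K)$. So we can take $U=U_b$, with $b\in B_N(k)$ as in the theorem.
\end{proof}

Passing to the limit gives an archimedean counterpart of the surjectivity of the norm residue
map in top degree.

\begin{cor}
Let $F$ be a finitely generated field of transcendence degree $d$ over $\Q$ or over $\C$. Then
the regulator maps $K^M_{d+1}(F)\otimes\R$ onto the real Deligne cohomology
$\varinjlim_U T(U)$, where $U$ runs over the smooth affine models of $F$.
\end{cor}

We turn to the lower degrees, and take $k=\C$. Say that a class in $H^j(U,\R)$ is
\emph{locally spanned} if its restriction to some dense open set $U'$ is a real combination of
real regulators of elements of $CH^{j+1}(U',j+1)$ with trivial image in $BH^{j+1}(U')$. By
corollary~\ref{cor:basis}, this is true of every class when $j=\dim U$.

\begin{cor}\label{cor:lower}
Let $U$ be a smooth connected complex variety. Every class $\alpha\in H^j(U,\R)$ in the subring
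generated by $H^1(U,\R)$ is locally spanned.
\end{cor}

\begin{proof}
The quasi-Albanese map $a:U\to G$, to a semiabelian variety, induces an isomorphism on $H^1$
\cite{iitaka}. So $\alpha=a^*\alpha_0$ with $\alpha_0\in H^j(G,\R)$. The group $G$ has only
countably many algebraic subgroups. We can therefore find a smooth connected affine curve
$C\to G$ whose image contains $0$ and lies in no proper subgroup. The sum map $C^m\to G$ is then
dominant for large $m$, and we take $m\ge j$. Translations act trivially on the cohomology of
$G$, so after translating $a$ we may assume that $U\times_GC^m\to U$ is dominant. After
shrinking $U$, there is then a connected finite \'etale cover $p:Y\to U$ such that $a\circ p$
lifts to $C^m$.

By K\"unneth's formula, $p^*\alpha$ is a sum of classes $\phi^*\eta$, where $\phi:Y\to C^j$ is a
morphism and $\eta\in H^j(C^j,\R)$. If $\phi$ is not dominant, then a dense open subset of $Y$
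maps into an affine variety of dimension less than $j$, and $\phi^*\eta$ vanishes there. If
$\phi$ is dominant, then $\phi^*\eta$ is locally spanned because $\eta$ is. The regulator commutes
with finite \'etale pushforward, so $\alpha=p_*p^*\alpha/\deg p$ is locally spanned.
\end{proof}

\begin{cor}
Let $U$ be a semiabelian variety or a product of smooth curves, and let $n\geq1$. There is a dense
open set $U'\subseteq U$ such that the image of $H^n_\cH(U,\Q(n))$ in $H^n_\cH(U',\Q(n))$ lies in
the closure of the image of $CH^n(U',n)\otimes\Q$.
\end{cor}

\begin{proof}
By \cite{ak}, $CH^n(U,n)\otimes\Q$ maps onto $BH^n(U)$. It remains to approximate the classes
coming from $H^{n-1}(U,\C)/H^{n-1}(U,\Q(n))$. As $\Q$ is dense in $\R$, it suffices to show that
$H^{n-1}(U,\R)$ is locally spanned. The ring $H^*(U,\R)$ is generated by $H^1$ and by divisor
classes, and the latter vanish on a dense open set. Now apply corollary~\ref{cor:lower}.
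\end{proof}

Say that Beilinson's conjecture holds for a function field in degree $n$ if every class in
$H^n_\cH(U,\Q(n))$, on every smooth model $U$, lies in the closure of the image of the regulator
after shrinking $U$.

\begin{cor}
Beilinson's conjecture holds in all degrees for the function field of a complex curve. It holds in
all degrees for the function field of a complex surface if and only if the Beilinson--Hodge
conjecture holds in degree $2$ at the generic point. This is the case when a smooth projective
model has $CH_0\otimes\Q=\Q$.
\end{cor}

\begin{proof}
In degree $1$ the regulator is an isomorphism \cite{ev}. In degree $d+1$ we use
corollary~\ref{cor:basis}, and above that degree the target vanishes on affine models. This leaves
degree $2$ on a surface, where the continuous half is corollary~\ref{cor:lower} with $j=1$. The
last statement follows from \cite{chatz}.
\end{proof}

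By the recently announced proof of Bloch's conjecture \cite{openai}, the hypothesis on $CH_0$ holds
for all surfaces with $p_g=q=0$.

\end{document}
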